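# Computational Lower Bounds for Link Prediction from Worst-Case Lattice Problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Computational lower bounds for link prediction and community detection usually assume that some planted subgraph is hard to detect on average. We derive such hardness from a worst-case assumption. Consider a random bipartite graph of density $p=n^{-\alpha}$, $\alpha<1/2$, with a hidden block of density $2p$ and about $k$ vertices on each side. Exhaustive search detects the block once $kp\gg\log n$. We show that, for any $0<b<1$, a polynomial-time test at $kp=(\log n)^{1+b}$ would solve Ring-LWE in dimension $N$ in time $2^{N^{1/2+\varepsilon}}$. It would therefore give a quantum algorithm of that speed for approximating short independent vectors within $2^{N^{b/2+\varepsilon}}$ in every ideal lattice of a power-of-two cyclotomic ring. Unless this is possible, efficient link prediction misses the minimax rate by an unbounded factor. A second reduction gives worst-case hardness for certifying the independence number of a sparse Erdős–Rényi graph within a power of $\log n$.

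*MSC:* Primary 68Q17; secondary 62C20, 05C80.

*Key words:* Link prediction, computational lower bounds, planted dense subgraph, Ring-LWE, worst-case to average-case reduction.

## Introduction

Link prediction asks for the connection probabilities of a network, given one random realisation of it. When the signal is confined to a few vertices, likelihood methods locate it by searching through subsets. All known fast methods need a stronger signal.

Baldin and Berthet (2018) proved that such a loss is unavoidable in matrix logistic regression, provided that dense subgraphs of random graphs are hard to detect. The lower bounds of Berthet and Rigollet (2013), Hajek et al. (2015) and Brennan et al. (2018) have the same form. These results transfer a gap between statistics and computation from a planted graph problem to other problems. The existence of the first gap is assumed.

One would like to derive that gap from the hardness of a problem on its worst inputs, as is done in lattice-based cryptography. We do this for sparse networks. To our knowledge, it is the first reduction from a standard worst-case problem to planted dense subgraph detection, and the first to certifying the independence number of an Erdős–Rényi graph.

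**Our contribution:** Section 1 defines the problems, and Section 2 records what is possible without computational limits. Section 3 contains the main results.

- Theorem 10 maps Ring-LWE, with vanishing error in total variation, to the bipartite planted dense subgraph problem of Hajek et al. (2015).
- Corollaries 11 and 12 give the worst-case statement and the lower bound for estimation.
- Theorem 14 treats the certification of independent sets.

Figure 1 shows the range covered. The gap we prove is polylogarithmic, whereas the conjectured gap is polynomial. We do not prove the planted clique conjecture. Section 4 discusses these limits, and the appendix proves three lemmas.

| Size of the hidden block | Status of detection |
|---|---|
| $kp\ll\log n$ | impossible |
| $\log n\ll kp\le(\log n)^{2-\varepsilon}$ | possible, but hard under lattice assumptions (this paper) |
| larger $k$, up to $n^{1/2+\alpha/4-\varepsilon}$ | hard under a planted clique conjecture (Hajek et al., 2015) |

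*Figure 1. Boundaries for detection when $p=n^{-\alpha}$ and $0<\alpha<1/2$.*

**Notation:** We write $L=\log n$ and $[n]=\{1,\dots,n\}$. Total variation distance is $\mathrm{TV}$. We use that $\mathrm{TV}\le\frac12\sqrt{\chi^2}$ and that $1+\chi^2$ is multiplicative over product measures. Inequalities between measures hold pointwise. The independence number of $G$ is $\operatorname{ind}(G)$. Algorithms may be randomised, and we ignore exponentially small errors from finite-precision sampling.

## 1. Problem description

### 1.1. Generative model

We observe the adjacency matrix $Y\in\{0,1\}^{n\times n}$ of a bipartite graph. Its entries are independent, with

$$\mathbf P_\Theta(Y_{il}=1)=p(1+\Theta_{il}),\qquad \Theta=\xi\zeta^\top,\quad \xi,\zeta\in\{0,1\}^n.$$

The log-odds of an edge equal a known intercept plus a multiple of $\xi_i\zeta_l$. This is a matrix logistic regression with identity covariates. Its parameter is block-sparse and has rank at most two after symmetrisation. In contrast with Baldin and Berthet (2018), the intercept diverges, because the network is sparse.

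**Definition 1 (Dense subgraph detection).** Under $\mathbf P_0$ we have $\Theta=0$. Under $\mathbf P_1$ the entries of $\xi$ and $\zeta$ are independent Bernoulli variables with mean $k/n$. The error of a test $\psi$ is
$$\operatorname{err}(\psi)=\mathbf P_0(\psi=1)+\mathbf P_1(\psi=0).$$

Our second problem concerns the ordinary random graph $G(n,p)$ and involves no planted distribution.

**Definition 2 (Certification).** An algorithm *certifies the bound $k$* if it accepts $G(n,p)$ with probability at least $2/3$, and accepts each graph with $\operatorname{ind}(G)\ge k$ with probability at most $1/3$.

### 1.2. Comparison with other work

**Planted subgraphs.** Definition 1 is the bipartite model of Hajek et al. (2015, Section 4.3), who derive its hardness from a planted biclique conjecture. Rotenberg et al. (2023) prove low-degree lower bounds for planted bipartite subgraphs. Hirahara and Shimizu (2024) show that planted clique is equivalent to a clique problem on incompressible graphs. That problem is formally worst-case, but its inputs are by definition close to random.

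**Independent sets.** Krivelevich and Vu (2002) approximate the independence number within $O(\sqrt{np}/\log n)$ in expected polynomial time over $G(n,p)$, for $p\ge n^{-1/2+\varepsilon}$. Jones et al. (2021) prove lower bounds for sum-of-squares certificates. Worst-case to average-case reductions on $G(n,p)$ are known for counting cliques (Boix-Adserà et al., 2019). They use the algebraic structure of counting.

**Lattices in statistics.** Worst-case lattice problems give hardness for Gaussian mixtures (Bruna et al., 2021), sparse regression (Gupte et al., 2024), tensor completion (Bangachev et al., 2024), and perceptron and partitioning problems (Vafa and Vaikuntanathan, 2025). The closest to our work is Bangachev et al., who turn dense noisy equations into sparse ones. An earlier link between random constraints and bicliques is due to Feige (2002).

**Techniques.** We borrow the splitting of Ring-LWE samples modulo prime ideals from Lyubashevsky et al. (2013), and the generation of samples by subset sums from Regev (2009). A norm bound below is the usual distance bound for number field codes (Guruswami, 2003). Poisson intermediate models appear in Brennan et al. (2018). Second moments over overlap matrices appear in Achlioptas and Naor (2005) and Banks et al. (2016). The new step is to let a rare sample with zero error produce all the extra edges of one planted vertex, while hiding the other samples statistically.

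### 1.3. Parameter space

For estimation we use the class
$$\mathcal P_k=\{\xi\zeta^\top:\ \xi,\zeta\in\{0,1\}^n,\ \|\xi\|_0,\|\zeta\|_0\le 2k\},$$
and the risk
$$\mathcal R(\hat\Theta)=\max_{\Theta\in\mathcal P_k}\mathbf E_\Theta\|\hat\Theta-\Theta\|_F^2.$$
Estimators may output any real matrix. The sequences $p=p_n$ and $k=k_n\ge1$ are computable in time $n^{O(1)}$.

**Assumption 3.** There are constants $\alpha\in(0,1)$, $\beta\in(0,1]$ and $\delta>0$ such that
$$n^{-\alpha}\le p\le\exp(-\delta L^\beta).$$

The case $p=n^{-\alpha}$ has $\beta=1$. Smaller $\beta$ allows densities $n^{-o(1)}$.

## 2. Maximum likelihood estimation

The following standard bound is our statistical benchmark.

**Proposition 4.** The maximum likelihood estimator over $\mathcal P_k$ has risk $O(kL/p)$. If $k\to\infty$, any estimator $\hat\Theta$ gives a test $\psi=\mathbf 1\{\|\hat\Theta\|_F\ge k/4\}$ with
$$\operatorname{err}(\psi)\le 32\,\mathcal R(\hat\Theta)/k^2+o(1).\tag{2.1}$$
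In particular, detection with vanishing error is possible when $kp/L\to\infty$.

*Proof.* The Hellinger affinity of the Bernoulli laws with means $p$ and $2p$ is at most $1-cp$, where $c=(\sqrt2-1)^2/2$. Apply Markov's inequality to the square root of the likelihood ratio. A given $\Theta'$ then has likelihood at least that of the true $\Theta$ with probability at most $\exp(-cp\|\Theta'-\Theta\|_F^2)$. Since $|\mathcal P_k|\le(n+1)^{4k}$,
$$\mathbf P_\Theta\big(cp\|\hat\Theta-\Theta\|_F^2\ge4k\log(n+1)+x\big)\le e^{-x}.$$
Integrating proves the first claim.

Under $\mathbf P_1$, with probability $1-o(1)$ we have $\Theta\in\mathcal P_k$ and $\|\Theta\|_F\ge k/2$. An error of either type then requires $\|\hat\Theta-\Theta\|_F\ge k/4$. Markov's inequality gives (2.1). ∎

## 3. Computational lower bounds

### 3.1. The Ring-LWE problem

Let $N$ be a power of two, let $\mathcal O_N=\mathbb Z[Z]/(Z^N+1)$, and let $q\ge N^4$ be an integer. An input consists of $N^3$ pairs $(a_i,y_i)\in(\mathcal O_N/q)^2$, of one of two kinds.

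- In a *uniform* input, all entries are independent and uniform.
- In a *structured* input, $y_i=a_iz+e_i$. The $a_i$ and the secret $z$ are independent and uniform, and the errors $e_i\in\mathcal O_N$ are independent of them.

The errors come from the Gaussian family $\Upsilon_{N/q}$ of Peikert et al. (2017), multiplied by $qN$ and rounded to integer coefficients. Our reductions use only two properties of this law. It can be sampled efficiently, and with probability $1-N^{-\omega(1)}$,
$$\text{every coefficient of every }e_i\text{ has absolute value at most }N^3.\tag{3.1}$$
The *advantage* of an algorithm is the absolute difference of its acceptance probabilities on the two kinds of input.

**Definition 5.** For $\gamma,\tau\in(0,1)$, the hypothesis $\mathsf{RLWE}(\gamma,\tau)$ is as follows. For every efficiently computable sequence of moduli $N^4\le q\le2^{N^\gamma}$, no algorithm running in time $2^{O(N^\tau)}$ has advantage at least $1/N$ for all large powers of two $N$.

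Lattice reduction (Schnorr, 1987) solves the problem when $\gamma+\tau>1$. The usual conjecture is that these exponents cannot be improved.

**Conjecture 6.** $\mathsf{RLWE}(\gamma,\tau)$ holds whenever $\gamma+\tau<1$.

Each instance of the hypothesis follows from a worst-case assumption. The shortest independent vectors problem (SIVP) asks for $N$ linearly independent lattice vectors whose maximal length is within a given factor of the optimum. We use the following case of the main theorem of Peikert et al. (2017).

**Theorem 7 (Peikert, Regev and Stephens-Davidowitz).** For any such modulus $q$, SIVP with factor $qN^{O(1)}$ on arbitrary ideal lattices of $\mathcal O_N$ reduces, in quantum polynomial time, to distinguishing the two inputs with non-negligible advantage.

Ideal lattices admit special quantum algorithms. Heuristically, the factor $2^{\tilde O(\sqrt N)}$ is attainable in polynomial time (Cramer et al., 2017). After exponential precomputation, the factor $2^{\tilde O(N^\gamma)}$ is attainable in time $2^{\tilde O(N^{1-2\gamma})}$ (Pellet-Mary et al., 2019). Neither algorithm reaches the range $2\gamma+\tau<1$. That range already gives unbounded gaps in both of our theorems.

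### 3.2. From ring samples to hidden sets

Both reductions use the same parameters. Fix positive rationals $b,\beta,\varepsilon,\mu$ such that
$$\varepsilon<\beta,\qquad b+3\varepsilon<1,\qquad \mu\le1-\varepsilon,\qquad \nu:=\mu+\beta-\varepsilon>1.$$
Rationality is no restriction, since we may slightly increase $b$ and decrease $\beta$ in the theorems below.

For a large power of two $N$, put $n=\lceil\exp(N^{1/\nu})\rceil$, so that $N\asymp L^\nu$. Choose powers of two $m,d$ with $md=N$, and an integer $t$, such that
$$m\asymp L^\mu,\qquad d\asymp L^{\beta-\varepsilon},\qquad t\asymp L^{b+3\varepsilon}.$$
Set $K=mt$, $\theta=L^{-\varepsilon}$ and $J=\lceil15/\varepsilon\rceil$. For large $N$ we have $K\le L^2$, and hence
$$K(2\theta)^{J+1}\le K^{-6}.\tag{3.2}$$

**Lemma 8.** There are $t$ distinct primes congruent to $1$ modulo $2m$, each greater than $K$ and at most $K^{O(1)}$.

Let $q$ be their product. Then $q\ge N^4$ and $\log q=O(t\log L)$. So an algorithm with running time $n^{O(1)}$ and advantage at least $1/N$ contradicts $\mathsf{RLWE}(\gamma,\tau)$ whenever
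$$\gamma>(b+3\varepsilon)/\nu\qquad\text{and}\qquad\tau>1/\nu.\tag{3.3}$$

Let $R=\mathbb Z[X]/(X^m+1)$. The polynomial $X^m+1$ has $m$ distinct roots modulo each of our primes. Therefore
$$R/q\cong\prod_{v=1}^K\mathbb F_v,\qquad\mathbb F_v=R/\mathfrak p_v,$$
where the $\mathfrak p_v$ are distinct prime ideals. The orders $P_v=|\mathbb F_v|$ satisfy $K<P_v\le K^{O(1)}$.

Choose integers $s_v$ with $2JKP_v^d\le s_v\le n$. Under Assumption 3 the lower bound holds for all $s_v\ge\theta/(pP_v)$, because
$$\log(2JKP_v^{d+1}/\theta)=O(L^{\beta-\varepsilon}\log L)=o(\log(1/p)).$$
Define *blocks* $W_v=[s_v]\times\mathbb F_v$, and let $W$ be their disjoint union. A *bundle* is a list of $J$ elements from each block. Let $U$ be the uniform law on bundles. Given subsets $S_v\subset W_v$ with union $S$, let $U_S$ be the uniform law on bundles whose entries all lie in $S$.

**Lemma 9.** There are explicit numbers $\rho\in(0,1)$ and $\Gamma\ge1$ with $\log(\Gamma/\rho)=O(m\log L)$, and an algorithm that turns a Ring-LWE input into $n$ bundles in time $n^{O(1)}$, with the following properties.

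1. For a uniform input, the law of the output is within total variation $1/n$ of $U^{\otimes n}$.
2. For a structured input, condition on the secret and on errors satisfying (3.1). The law of the output is then within $1/n$ of
$$\big(\rho\,U_S+(1-\rho)V\big)^{\otimes n}.$$
Here $|S_v|=s_v$, the set $S$ is efficiently computable from the secret, and $V$ is a probability measure with $V\le\Gamma U$.

The proof is in Appendix A.2. The component $U_S$ comes from samples with zero error. This event has probability $\exp(-O(m\log L))$, but it forces a coincidence in each of $K=mt$ blocks. The ratio $t$ is the source of the gap. Note that $\Gamma/\rho=n^{o(1)}$.

### 3.3. Reduction to dense subgraph detection

**Theorem 10.** Let Assumption 3 hold with $\alpha<1/2$. Let $0<b<1$ and $k\le L^{1+b}/p$. Suppose that $\mathsf{RLWE}(\gamma,\tau)$ holds for some
$$\gamma>\frac b{1+\beta},\qquad\tau>\frac1{1+\beta}.$$
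Then every polynomial-time test satisfies $\limsup_n\operatorname{err}(\psi)\ge1$. Under Conjecture 6, this holds for every $b<\beta$.

Theorem 7 turns this into a worst-case statement.

**Corollary 11.** Let $p=n^{-\alpha}$ with $0<\alpha<1/2$, and let $k=L^{1+b}/p$ with $0<b<1$. Suppose a polynomial-time test has $\limsup_n\operatorname{err}(\psi)<1$. Then, for every $\varepsilon>0$, a quantum algorithm solves SIVP with factor $2^{N^{b/2+\varepsilon}}$ on every ideal lattice of $\mathcal O_N$ in time $2^{O(N^{1/2+\varepsilon})}$.

Inequality (2.1) gives the consequence for link prediction.

**Corollary 12.** Under the hypotheses of Theorem 10, with $k=L^{1+b}/p$, every polynomial-time estimator satisfies
$$\limsup_n\ \mathcal R(\hat\Theta)/k^2\ge1/32.$$
The minimax risk is $O(k^2/L^b)$.

The reduction will spread the extra edges of a planted vertex slightly too evenly over the blocks. The next lemma, proved in Appendix A.3, shows that this cannot be seen when the blocks are hidden.

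**Lemma 13.** Let $K\ge2$ and $|S|=Ks$. Let $\kappa:S\to[K]$ be uniform among maps with all fibres of size $s$. Let $r\le Ks$. For each $i\le r$, let $\Pi_i$ be a law on $[K]^{h_i}$ with uniform one-dimensional marginals and $\chi^2$-divergence at most $2K^{-6}$ from the uniform law.

Draw one word from each $\Pi_i$, independently. Replace each letter $v$ by an independent uniform element of $\kappa^{-1}(v)$. Then the joint law of the resulting sequences, averaged over $\kappa$, has $\chi^2$-divergence at most $4/K$ from the uniform law on $\prod_iS^{h_i}$.

*Proof of Theorem 10.* Take $\mu=1-\varepsilon$, so that $\nu=1+\beta-2\varepsilon$. Choose $\varepsilon$ small enough for (3.3). Take $s_v=s=\lceil\theta/p\rceil$ for all $v$. Then $|W|\le n^{\alpha+o(1)}$, and we identify $W$ with a set of columns.

Define
$$\lambda=-\log(1-p),\qquad\lambda'=-\log(1-2p)-\lambda,\qquad D=\lambda'Ks,\qquad\eta=\frac k{n\rho}.$$
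Then $\lambda\sim\lambda'\sim p$ and $D\sim K\theta\asymp L^{1+b+\varepsilon}$. Moreover,
$$\frac k{Ks}=O(L^{-\varepsilon}),\qquad n\eta^2\Gamma^2\le n^{2\alpha-1+o(1)}\to0.\tag{3.4}$$

Call a word over $[K]$ *admissible* if no letter occurs more than $J$ times. By (3.2), a uniform word of length $h\le2K\theta$ is inadmissible with probability at most
$$K(h/K)^{J+1}\le K^{-6}.\tag{3.5}$$

*The reduction.* Use Lemma 9 to give each row its own bundle. Then do the following.

1. Fill an $n\times n$ matrix with independent Poisson variables of mean $\lambda$.
2. Declare each row *active* independently with probability $\eta$.
3. For each active row, draw $h\sim\mathrm{Poisson}(D)$. If $h>2K\theta$, leave the row unchanged. Otherwise draw a uniform admissible word of length $h$. For the $j$th occurrence of the letter $v$, add one in the column given by the bundle's $j$th entry in $W_v$.
4. Permute the columns uniformly at random, and replace every positive entry by $1$.
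5. Keep each column independently with probability $k/(Ks)$. Replace the other columns by fresh Bernoulli variables of mean $p$.

This takes time $n^{O(1)}$. We show that the output law is within $o(1)$ of $\mathbf P_0$ for a uniform input, and within $o(1)$ of $\mathbf P_1$ for a structured input.

*Uniform input.* By Lemma 9, we may take the bundles to be independent and uniform. Let $Q$ be the law of a row after step 1, and let $H$ be the law of an active row after step 3.

Suppose step 3 had neither the cap on $h$ nor the admissibility condition. The added points would then form a Poisson process. The row would have a product Poisson law $Q'$, with mean $\lambda+\lambda'/P_v$ on $W_v$ and mean $\lambda$ outside $W$. By (3.5), it follows that $H\le2Q'+Q$.

Since $P_v>K$,
$$\int\Big(\frac{dQ'}{dQ}\Big)^2dQ=\exp\Big(\sum_{v=1}^K\frac{s\lambda'^2}{\lambda P_v}\Big)\le e^{2\theta}\le2.$$
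Hence $\int(dH/dQ)^2dQ\le(2\sqrt2+1)^2<15$. For any probability measure $H'\le\Gamma H$ and any $\eta'\le\eta$, we obtain from (3.4) that
$$\chi^2\Big(\big((1-\eta')Q+\eta'H'\big)^{\otimes n}\,\Big\|\,Q^{\otimes n}\Big)\le(1+15\eta^2\Gamma^2)^n-1\to0.\tag{3.6}$$

Take $H'=H$ and $\eta'=\eta$. After step 3 the matrix is within $o(1)$ of $Q^{\otimes n}$. Steps 4 and 5 map $Q^{\otimes n}$ to $\mathbf P_0$.

*Structured input: unplanted rows.* Condition on the secret and on errors satisfying (3.1). Replace the bundles by independent draws from the mixture in Lemma 9. Call a row *planted* if it is active and its bundle comes from the component $U_S$. Rows are planted independently with probability $\eta\rho=k/n$. Condition on the set of planted rows.

Each other row has law $(1-\eta')Q+\eta'H'$, where
$$\eta'=\frac{\eta(1-\rho)}{1-\eta\rho}\le\eta$$
and $H'$ is the law of an active row whose bundle has law $V$. As $V\le\Gamma U$, we have $H'\le\Gamma H$. By (3.6), we may replace all unplanted rows by independent draws from $Q$, at a cost of $o(1)$.

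*Structured input: planted rows.* By Markov's inequality and (3.4), there are at most $Ks$ planted rows with probability $1-o(1)$. Also
$$\mathbf P\big(\mathrm{Poisson}(D)>2K\theta\big)=e^{-\Omega(K\theta)}\le n^{-2}.$$
So with probability $1-o(1)$ no planted row exceeds the cap. Condition on the lengths $h_i$ of their words.

After the column permutation, $S$ is a uniform set of $Ks$ columns. Given this set, its division into the classes $S_v$ is a uniform partition into labelled classes of size $s$. The law $Q$ is invariant under permutations, so this partition now affects only the points added to planted rows.

Given its word, each such point is an independent uniform element of the class named by its letter. By symmetry, the uniform law on admissible words has uniform marginals. By (3.5), its $\chi^2$-divergence from the uniform law is at most $2K^{-6}$. Lemma 13 therefore lets us replace all added points by independent uniform points of $S$, at a cost of $o(1)$.

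Now remove the conditioning on the $h_i$. Up to a further error $o(1)$, each planted row receives a Poisson process of intensity $D/|S|=\lambda'$ on $S$. After step 4, the entries are independent given $S$ and the planted rows. They have mean $2p$ where a planted row meets $S$, and mean $p$ elsewhere.

After step 5, the remaining columns of $S$ form a uniform set whose size is $\mathrm{Bin}(Ks,k/(Ks))$. A binomial law with success probability $\pi$ is within total variation $\pi$ of the Poisson law with the same mean (Barbour and Hall, 1984). So this size law is within $k/(Ks)+k/n=o(1)$ of $\mathrm{Bin}(n,k/n)$. The output law is thus within $o(1)$ of $\mathbf P_1$, uniformly in the secret and the errors.

*Conclusion.* Suppose a polynomial-time test has $\limsup_n\operatorname{err}(\psi)<1$. Applied to the output, it has constant advantage for all large $N$ and runs in time $n^{O(1)}$. By (3.3), this contradicts $\mathsf{RLWE}(\gamma,\tau)$. ∎

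### 3.4. Reduction to certification of independent sets

A first moment bound gives $\operatorname{ind}(G(n,p))\le(2+o(1))L/p$ with high probability. We show that even a much weaker bound is hard to certify.

**Theorem 14.** Let Assumption 3 hold, and let $0<b<\beta$. Suppose that $\mathsf{RLWE}(\gamma,\tau)$ holds for some
$$\gamma>\frac b{1+\beta-b},\qquad\tau>\frac1{1+\beta-b}.$$
Then no polynomial-time algorithm certifies the bound $L^{1+b}/p$ for all large $n$. Under Conjecture 6, this holds for every $b<\beta/2$.

**Remark 15.** Suppose an algorithm always returns a number between $\operatorname{ind}(G)$ and $(L^b/3)\operatorname{ind}(G)$. If its expected running time on $G(n,p)$ were polynomial, truncating it would give a certifier. So Theorem 14 also excludes such approximation algorithms. By Theorem 7, both conclusions follow from worst-case hardness of SIVP on ideal lattices.

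*Proof of Theorem 14.* Take $\mu=1-b-3\varepsilon$, so that $\nu=1+\beta-b-4\varepsilon$. Choose $\varepsilon$ small enough for (3.3). Put $s_v=\lceil\theta/(pP_v)\rceil$ and $T=\lceil L^{b+2\varepsilon}\rceil$. Then
$$K\asymp L,\qquad|W_v|\sim\theta/p,\qquad p|W|\asymp L^{1-\varepsilon},\qquad T\log(2/\rho)=o(L).\tag{3.7}$$

*From a bundle to a neighbourhood.* Let $\lambda=-\log(1-p)$. For each $v$, draw $h_v\sim\mathrm{Poisson}(\lambda|W_v|)$ and mark $h_v$ points of $W_v$. Take the first $\min(h_v,J)$ points from the bundle, and choose the rest uniformly.

If the bundle is uniform, each point of $W$ is marked independently with probability $p$. If the bundle comes from $U_S$ and every $h_v\le J$, no point of $W\setminus S$ is marked. Call the second event *success*. By (3.2), success has probability at least $\rho/2$ under the mixture in Lemma 9. Note also that $|W\setminus S|\ge|W|/2$.

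*The graphs.* Divide the vertices into layers $A_1,\dots,A_T$ of nearly equal size. Stage $i$ generates the edges inside $A_i$ and the edges from $A_i$ to later layers. A *plain* stage draws them independently with probability $p$.

A stage *driven by* a Ring-LWE input uses sets $I_1,\dots,I_{i-1}$ from the earlier stages, and runs as follows.

1. Draw the edges inside $A_i$ independently with probability $p$.
2. Let $C_i$ be the set of vertices of $A_i$ with no neighbour in $I_1\cup\dots\cup I_{i-1}$. Scan $C_i$ in order and build an independent set greedily, stopping at size $|W|$. Identify this set with $W$. If the scan fails, put $I_i=\emptyset$ and finish as a plain stage.
3. Give each vertex of the later layers its own bundle from Lemma 9, and join it to the points of $W$ that it marks. Draw all other edges of the stage independently with probability $p$.
4. If the input is structured, let $I_i\subset A_i$ be the copy of $W\setminus S$.

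Let $G_i$ be the graph whose first $i$ stages are driven by independent structured inputs and whose other stages are plain. Thus $G_0$ has law $G(n,p)$.

*The graph $G_T$ has a large independent set.* At a total cost of $o(1)$, we may assume (3.1) at every stage and use the ideal bundles of Lemma 9. Draw all bundles and counts in advance. Successes are independent across vertices and stages.

A vertex of $A_i$ that succeeds at every earlier stage belongs to $C_i$. By (3.7), this has probability at least $(\rho/2)^T=n^{-o(1)}$. So with high probability $|C_i|\ge n^{1-o(1)}$ for all $i$.

The edges inside $A_i$ are independent of $C_i$. Until the greedy scan stops, it accepts each vertex with conditional probability at least $(1-p)^{|W|}=n^{-o(1)}$. Since $|W|\le n^{\alpha+o(1)}$ and $\alpha<1$, a Chernoff bound shows that all $T$ scans finish with high probability.

By construction, $I_1\cup\dots\cup I_T$ is independent. With probability $1-o(1)$ it has size at least
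$$T|W|/2\asymp L^{1+b+\varepsilon}/p.$$

*The distinguisher.* A certifier accepts $G_0$ with probability at least $2/3$, and accepts $G_T$ with probability at most $1/3+o(1)$.

Given an input, choose $i\in[T]$ uniformly. Drive the first $i-1$ stages by structured inputs that we generate ourselves. We know their secrets, so we can compute $I_1,\dots,I_{i-1}$. Drive stage $i$ by the given input, make the later stages plain, and run the certifier. The set $I_i$ is never needed.

A structured input produces $G_i$. A uniform input produces a graph within total variation $1/n$ of $G_{i-1}$. By telescoping, the advantage is at least
$$\frac{1/3-o(1)}T-\frac1n\ge\frac1N.$$
By (3.3), this contradicts $\mathsf{RLWE}(\gamma,\tau)$. ∎

## 4. Concluding remarks

A gap between statistics and computation for planted subgraphs can be derived without any conjecture about random graphs. The hard distributions in Theorems 10 and 14 are the usual ones, and contain no visible algebraic structure.

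The results fall short of the planted clique conjecture in three ways.

- **The gap is polylogarithmic.** The zero-error event must have probability at least $1/n$, which limits $m$ to about $\log n$. The blocks must contain all coefficient vectors, which limits $d$ to about $\log(1/p)$. Lattice reduction then limits the size of the modulus, and with it the gap, to about $\log(1/p)$.
- **The graphs are sparse.** We reach $p=\exp(-L^\beta)$ for every $\beta>0$, but not constant $p$.
- **The planted block in Theorem 10 is bipartite.** The errors select its rows and the secret selects its columns. We do not know how to make the two sets coincide.

The worst-case assumption is also quantum and subexponential, and concerns ideal lattices. It would be interesting to replace it by an assumption on general lattices.

## References

Achlioptas, D. and Naor, A. (2005). The two possible values of the chromatic number of a random graph. *Ann. of Math.* **162**.

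Baldin, N. and Berthet, Q. (2018). Optimal link prediction with matrix logistic regression. arXiv preprint.

Bangachev, K., Bresler, G., Tiegel, S. and Vaikuntanathan, V. (2024). Near-optimal time-sparsity trade-offs for solving noisy linear equations. arXiv:2411.12512.

Banks, J., Moore, C., Neeman, J. and Netrapalli, P. (2016). Information-theoretic thresholds for community detection in sparse networks. *COLT*.

Barbour, A. D. and Hall, P. (1984). On the rate of Poisson convergence. *Math. Proc. Cambridge Philos. Soc.* **95**.

Berthet, Q. and Rigollet, P. (2013). Complexity theoretic lower bounds for sparse principal component detection. *COLT*.

Boix-Adserà, E., Brennan, M. and Bresler, G. (2019). The average-case complexity of counting cliques in Erdős–Rényi hypergraphs. *FOCS*.

Brennan, M., Bresler, G. and Huleihel, W. (2018). Reducibility and computational lower bounds for problems with planted sparse structure. *COLT*.

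Bruna, J., Regev, O., Song, M. J. and Tang, Y. (2021). Continuous LWE. *STOC*.

Cramer, R., Ducas, L. and Wesolowski, B. (2017). Short Stickelberger class relations and application to Ideal-SVP. *EUROCRYPT*.

Dodis, Y., Ostrovsky, R., Reyzin, L. and Smith, A. (2008). Fuzzy extractors: how to generate strong keys from biometrics and other noisy data. *SIAM J. Comput.* **38**.

Feige, U. (2002). Relations between average case complexity and approximation complexity. *STOC*.

Gupte, A., Vafa, N. and Vaikuntanathan, V. (2024). Sparse linear regression and lattice problems. arXiv:2402.14645.

Guruswami, V. (2003). Constructions of codes from number fields. *IEEE Trans. Inform. Theory* **49**.

Hajek, B., Wu, Y. and Xu, J. (2015). Computational lower bounds for community detection on random graphs. *COLT*; arXiv:1406.6625.

Hirahara, S. and Shimizu, N. (2024). Planted clique conjectures are equivalent. *STOC*.

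Hoeffding, W. (1963). Probability inequalities for sums of bounded random variables. *J. Amer. Statist. Assoc.* **58**.

Jones, C., Potechin, A., Rajendran, G., Tulsiani, M. and Xu, J. (2021). Sum-of-squares lower bounds for sparse independent set. *FOCS*.

Krivelevich, M. and Vu, V. H. (2002). Approximating the independence number and the chromatic number in expected polynomial time. *J. Comb. Optim.* **6**.

Linnik, Yu. V. (1944). On the least prime in an arithmetic progression I. *Mat. Sbornik* **15**.

Lyubashevsky, V., Peikert, C. and Regev, O. (2013). On ideal lattices and learning with errors over rings. *J. ACM* **60**.

Peikert, C., Regev, O. and Stephens-Davidowitz, N. (2017). Pseudorandomness of Ring-LWE for any ring and modulus. *STOC*.

Pellet-Mary, A., Hanrot, G. and Stehlé, D. (2019). Approx-SVP in ideal lattices with pre-processing. *EUROCRYPT*.

Regev, O. (2009). On lattices, learning with errors, random linear codes, and cryptography. *J. ACM* **56**.

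Rotenberg, A., Huleihel, W. and Shayevitz, O. (2023). Planted bipartite graph detection. arXiv:2302.03658.

Schnorr, C. P. (1987). A hierarchy of polynomial time lattice basis reduction algorithms. *Theoret. Comput. Sci.* **53**.

Vafa, N. and Vaikuntanathan, V. (2025). Symmetric perceptrons, number partitioning and lattices. *STOC*.

## Appendix A. Proofs

### A.1. Proof of Lemma 8

Linnik (1944) proved that every residue class coprime to a modulus $M\ge2$ contains a prime at most $M^{O(1)}$.

Let $B$ be the least power of two with $B\ge2K$. Then $2m$ divides $B$, and $t<B<4K$. The classes $1+iB$ modulo $B^2$, for $1\le i\le t$, are distinct and coprime to $B^2$. All their positive members exceed $K$ and are congruent to $1$ modulo $2m$. Take the least prime in each class. Exhaustive search finds these primes in time $K^{O(1)}$. ∎

### A.2. Proof of Lemma 9

*1. Passing to the smaller ring.* Embed $R$ in $\mathcal O_N$ by $X=Z^d$. Each $a\in\mathcal O_N$ has a unique expansion $\sum_{l<d}a^{(l)}Z^l$ with $a^{(l)}\in R$, and
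$$(az)^{(0)}=a^{(0)}z^{(0)}+X\sum_{l=1}^{d-1}a^{(l)}z^{(d-l)}.$$
Replace each pair $(a_i,y_i)$ by $(\mathbf a_i,y_i^{(0)})$, where $\mathbf a_i=(a_i^{(l)})_{l<d}\in(R/q)^d$. Uniform pairs remain uniform. Structured pairs satisfy
$$y_i^{(0)}=\langle\mathbf a_i,\mathbf z\rangle+e_i^{(0)},$$
for a vector $\mathbf z$ determined by $z$.

*2. Generating many samples.* We use the generalised leftover hash lemma (Dodis et al., 2008) in the following form. Let $g_1,\dots,g_\ell$ be independent and uniform in a finite abelian group $\mathcal G$. Let $c$ be uniform in $\{0,1\}^\ell$, and let $\varphi$ be a fixed function with at most $M$ values. On average over the $g_i$, the pair $(\sum_ic_ig_i,\varphi(c))$ is within total variation
$$\tfrac12\sqrt{|\mathcal G|M2^{-\ell}}$$
of the pair in which the first entry is replaced by an independent uniform element. The lemma applies because two distinct subset sums collide with probability exactly $1/|\mathcal G|$.

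To make a new sample, add up a uniformly random subset of the $\ell=N^3$ pairs. Then add to the last entry an element of $R$ whose coefficients are independent and uniform in $\{-N^6,\dots,N^6\}$.

For a uniform input, apply the lemma to the whole pairs, with $\varphi$ constant. For a structured input, apply it to the $\mathbf a_i$, with $\varphi(c)=\sum_ic_ie_i^{(0)}$. By (3.1), the coefficients of $\varphi(c)$ lie in $[-N^6,N^6]$.

We have $\log_2q\le N$, so in both cases the error per sample is at most $2^{-N^3/4}$. The new samples are independent given the input. Since $L\le N$, we can generate $Jn^2$ of them with total error at most $n^{-2}$.

We may thus treat the samples as independent. They are either uniform, or of the form
$$(\mathbf a,\ \langle\mathbf a,\mathbf z\rangle+e),$$
with $\mathbf a$ uniform and independent of $e$. The coefficients of $e$ are at most $2N^6$ in absolute value. Exactly one value of the added element cancels $\varphi(c)$, so
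$$\mathbf P(e=0)=(2N^6+1)^{-m}.$$

*3. Making a bundle.* Take $J$ samples. Modulo $\mathfrak p_v$ they give a matrix $A_v\in\mathbb F_v^{J\times d}$ and a vector $y_v\in\mathbb F_v^J$. By the Chinese remainder theorem, the $A_v$ are independent and uniform. Draw independent uniform matrices $M_v\in\mathrm{GL}_J(\mathbb F_v)$, and form $(M_vA_v,M_vy_v)$.

For each $v$, fix a map $\phi_v:[s_v]\to\mathbb F_v^d$ whose fibres have size $r_v$ or $r_v+1$, where $r_v=\lfloor s_v/P_v^d\rfloor\ge2JK$. Consider each row $(a,y)$ of $(M_vA_v,M_vy_v)$. Accept it with probability $|\phi_v^{-1}(a)|/(r_v+1)$, choose $x$ uniformly in $\phi_v^{-1}(a)$, and record $(x,y)\in W_v$.

If all $JK$ rows are accepted, output the recorded bundle. Otherwise start again with new samples. Each attempt succeeds with probability at least $1/2$. Allowing $n$ attempts per bundle adds an error of at most $n2^{-n}$.

For a given row, each $x\in[s_v]$ is accepted and chosen with the same probability $P_v^{-d}/(r_v+1)$. Hence the first coordinates of the output are independent and uniform. For a uniform input the second coordinates are too, independently of the first. This proves part 1.

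*4. Structured inputs.* Put $f_v(x)=\langle\phi_v(x),\mathbf z\bmod\mathfrak p_v\rangle$, and let $S_v\subset W_v$ be the graph of $f_v$. Then $|S_v|=s_v$.

Let $e_1,\dots,e_J$ now denote the errors of the $J$ samples, and let $w_v\in\mathbb F_v^J$ be their reductions modulo $\mathfrak p_v$. The $j$th entry of the bundle in $W_v$ is
$$\big(x_{vj},\ f_v(x_{vj})+(M_vw_v)_j\big).$$
The matrices $M_vA_v$ are uniform and independent of the errors and of the $M_v$. So acceptance and the coordinates $x_{vj}$ are independent of the errors and of the vectors $M_vw_v$.

All $J$ errors vanish with probability
$$\rho=(2N^6+1)^{-mJ},$$
and in that case the bundle has law $U_S$.

Otherwise, fix the errors and choose a nonzero one, $e$. If $w_v\ne0$, then $M_vw_v$ is a uniform nonzero vector. Its density with respect to the uniform law is at most $(1-P_v^{-J})^{-1}$. The product of these factors is at most $(1-1/K)^{-K}\le4$.

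If $w_v=0$, the density is at most $P_v^J$, and $e\in\mathfrak p_v$. Every complex embedding of $e$ has modulus at most $2mN^6$, so
$$\prod_{v:\,e\in\mathfrak p_v}P_v\le|R/eR|=|\operatorname{Norm}(e)|\le(2mN^6)^m.$$
Thus, given any errors that are not all zero, the bundle has density at most
$$\Gamma=4(2mN^6)^{mJ}$$
with respect to $U$. Averaging over these errors gives $V\le\Gamma U$. Finally, $J$ is constant and $\log N\asymp\log L$, so $\log(\Gamma/\rho)=O(m\log L)$. ∎

### A.3. Proof of Lemma 13

Let $F_i$ be the density of $\Pi_i$ with respect to the uniform law. Given $\kappa$, the $i$th sequence has density $F_i(\kappa(x_1),\dots,\kappa(x_{h_i}))$ with respect to the uniform law on $S^{h_i}$.

Let $\kappa'$ be an independent copy of $\kappa$. Define the doubly stochastic matrix
$$O_{vw}=|\kappa^{-1}(v)\cap\kappa'^{-1}(w)|/s.$$
With inner products taken under the uniform law,
$$1+\chi^2=\mathbf E_{\kappa,\kappa'}\prod_{i=1}^r\langle F_i,O^{\otimes h_i}F_i\rangle.$$

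The operator $O$ fixes constants and preserves functions of mean zero. Let $\sigma\le1$ be its norm on the latter. Decompose $F_i$ orthogonally according to the set of coordinates in which it is a function of mean zero. The operator $O^{\otimes h_i}$ preserves this decomposition, and has norm at most $\sigma^j$ on components of order $j$. The components of order one vanish, because $\Pi_i$ has uniform marginals. Therefore
$$0\le\langle F_i,O^{\otimes h_i}F_i\rangle\le1+\sigma^2\|F_i-1\|^2\le1+2K^{-6}\sigma^2.$$
Since $r\le Ks$, it follows that $1+\chi^2\le\mathbf E\,e^{u\sigma^2}$ with $u=2sK^{-5}$.

We have $\sigma\le K\max_{v,w}|O_{vw}-1/K|$. Each $sO_{vw}$ is hypergeometric, with $s$ draws and mean $s/K$. Hoeffding's (1963) inequality for sampling without replacement and a union bound give
$$\mathbf P(\sigma^2\ge x)\le2K^2e^{-2sx/K^2}.$$
As $u\le s/K^2$, we conclude that
$$\chi^2\le\int_0^\infty ue^{ux}\,\mathbf P(\sigma^2\ge x)\,dx\le\frac{2K^2u}{2s/K^2-u}\le\frac{2K^4u}s=\frac4K.\qquad∎$$
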